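\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\tT}{\widetilde\Theta}
\newcommand{\tr}{\tau_{\mathrm{route}}}
\newcommand{\tm}{\tau_{\mathrm{MCF}}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\Qsv}{Q^{\mathrm{sv}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathbf 1}
\newcommand{\im}{\mathrm i}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
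\newcommand{\nin}{\mathrm{in}}
\newcommand{\nout}{\mathrm{out}}
\newcommand{\pre}{s^{\leftarrow}_\theta}
\newcommand{\suf}{s^{\rightarrow}_\theta}

\title{Topology Dependent Bounds on Rounds of Quantum Communication:\\ The Server Model Equals the Two-Party Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every lower bound on two-party quantum communication gives a lower bound on rounds in every network. If two terminals of a quantum network can compute $f$ in $\tau$ rounds, then $Q^*(f)$ bits can be routed between them in $O(\tau)$ rounds, where $Q^*$ is entanglement-assisted communication complexity. Chattopadhyay, Langberg, Li and Rudra proved the classical version by having both players simulate the same nodes, which quantum players cannot do. We remove this obstacle by showing that the Server model of Elkin, Klauck, Nanongkai and Pandurangan, in which a party without input speaks for free, is equivalent to the two-party model up to a constant factor. This answers their question from 2014.

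Behind both results is a quantum analogue of the Braverman--Rao compression theorem: a protocol with $r$ messages and quantum information cost $I$ can be simulated with $O(I+r)$ qubits, however long its messages are. This also gives a direct sum theorem for bounded-round quantum protocols. The proof expresses the whole protocol as one sparse linear equation that has a solution of squared norm $O(I+r)$, and turns this equation into a quantum walk.
\end{abstract}

\section{Introduction}

This paper is about the number of rounds that a quantum network needs in order to compute a function. An instance consists of an undirected graph $G=(V,E)$, possibly with parallel edges, a set $K\subseteq V$ of $k$ terminals, and a function $f$ of the terminals' inputs. In a round, each node applies an arbitrary operation to its quantum memory and sends one qubit over each incident edge. The nodes know $G$ and may start from any joint entangled state that is independent of the inputs. We write $Q(f,G,K)$ for the least number of rounds after which, on every input, all terminals output the value of $f$ with probability at least $2/3$. For a two-party function, $Q^*(f)$ is its bounded-error quantum communication complexity with shared entanglement.

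For classical networks, Chattopadhyay, Langberg, Li and Rudra~\cite{CLLR17} sought round bounds that are tight on each topology, and found them for set disjointness, element distinctness and related functions. Their lower bounds rest on a simulation theorem. If two terminals compute $f$ in $\tau$ rounds, then the network can route as many bits between them in $4\tau$ rounds as the two-party complexity of $f$. The theorem uses $f$ as a black box. Its method is a cut that moves through the network over time. This method appears in the work of Das Sarma et al.~\cite{DHK12}, and Haeupler, Wajc and Zuzic~\cite{HWZ20,HWZ21} later developed it into universal lower bounds for distributed graph problems.

The quantum setting has lacked such a theorem. In the classical argument both players simulate the middle of the network, and a quantum state cannot be copied. Elkin, Klauck, Nanongkai and Pandurangan~\cite{EKNP14} therefore gave the middle to a third party, the \emph{server}, which has no input and whose messages are free. Classically the server adds no power. They left open whether the same is true for quantum protocols, and showed instead that the lower bounds derived from nonlocal games remain valid in its presence. Later work either goes through the server~\cite{WY22} or treats special cases, such as a path whose relays have bounded memory~\cite{LM18} or disjointness on a path~\cite{MN22}. Bounds derived from XOR games can be exponentially smaller than $Q^*(f)$~\cite{CMS19,ABT19,SdW19}, so these tools do not answer the basic question.
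\begin{quote}
\emph{Does every two-party quantum lower bound survive in an arbitrary network?}
\end{quote}
We show that it does, with the loss of only a constant factor.

\subsection{Overview of our results}

Let $\tr(G,\{a,b\},n')$ be the least number of rounds in which $a$ can route $n'$ bits to $b$. Our two-party results hold for partial Boolean functions $f$ and for relations $P$. A subscript on a complexity measure gives the allowed error. All constants in $O(\cdot)$ are absolute, and $0<\delta<1$ throughout.

\begin{thm}\label{thm:net}
For every graph $G$, terminals $a,b$ and function $f$,
\[
\tr\big(G,\{a,b\},Q^*(f)\big)=O\big(Q(f,G,\{a,b\})\big).
\]
For every relation $P$, we have $\tr\big(G,\{a,b\},Q^*_{\eps+\delta}(P)\big)=O\big(Q_\eps(P,G,\{a,b\})/\delta^2\big)$.
\end{thm}

The first bound is tight on every network whenever $f$ has a protocol with $O(1)$ messages and $O(Q^*(f))$ qubits, since each message can simply be routed. The theorem also carries the two general $k$-terminal lower bounds of~\cite{CLLR17}, in terms of Steiner tree packing and multicommodity flow, over to quantum protocols (Theorem~\ref{thm:k}).

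We obtain Theorem~\ref{thm:net} by answering the question of~\cite{EKNP14}. Write $\Qsv$ for complexity in the Server model. Trivially $\Qsv_\eps\le Q^*_\eps$.

\begin{thm}\label{thm:server}
For every relation $P$, we have $Q^*_{\eps+\delta}(P)=O\big(\Qsv_\eps(P)/\delta^2\big)$. In particular, $Q^*(f)=\Theta(\Qsv(f))$ for every function $f$.
\end{thm}

The server's messages may be arbitrarily long, but they carry little information. What we need, then, is a compression theorem whose cost does not depend on message lengths. It is our main technical result. Information cost is meant in the sense of Touchette~\cite{Tou15} and is defined in Section~\ref{sec:prelims}.

\begin{thm}\label{thm:comp}
Let $\Pi$ be a two-party quantum protocol with $r\ge1$ messages whose information cost on a pure input state $\psi$ is $I$. There is an entanglement-assisted protocol that communicates
\[
O\big((I+r)/\delta^2\big)
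\]
qubits and whose final state on $\psi$, together with the reference register, is within trace distance $\delta$ of the final state of $\Pi$.
\end{thm}

For classical protocols, the bound $O(I+r)$ is due to Braverman and Rao~\cite{BR14}. For quantum protocols, the information cost is known to be achievable in the limit of many copies~\cite{DY08,Tou15,DDPT26}. For a single copy, Touchette~\cite{Tou15} states the bound $O(r^2(I+r)/\delta^2)$, obtained one message at a time; see~\cite{ABJNT21} for later work on a single message. We do not use that bound, and it would relate the two models of Theorem~\ref{thm:server} only cubically. Unlike it, our simulation may increase the number of messages. Some dependence on $r$ or on the message lengths is unavoidable, because communication can be exponentially larger than information~\cite{ATYY17}.

Theorem~\ref{thm:comp} also gives a direct sum theorem for every function. For set disjointness, a bounded-round direct sum theorem was recently proved by Yao and Zhou~\cite{YZ26}.

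\begin{cor}\label{cor:ds}
If a protocol with $r$ messages and $q$ qubits solves $m$ independent instances of $f$, each with error at most $1/3$, then $Q^*(f)=O(q/m+r)$.
\end{cor}

\subsection{Overview of our proof techniques}

The passage from a network to the Server model combines the moving cut of~\cite{CLLR17} with the simulation of~\cite{EKNP14}. We then let Bob play the server in addition to his own part. A telescoping argument shows that a server protocol of cost $c$ becomes a two-party protocol with $O(c)$ messages and information cost $O(c)$.

Compressing these messages separately would require error $\delta/r$ for each, at a price polynomial in $r$. We treat all of them at once. Imagine that a message from Bob is spread by a random code over a long string, of which Alice holds a prefix and Bob the rest. Moving the boundary by one position costs one qubit. Bob can write the message into the string when the boundary is far enough to the left, and Alice can read it when the boundary is far enough to the right. Each threshold is a conditional surprisal, and their mean distance is half the information cost of the message. However, the two thresholds do not commute, and neither player knows the other's.

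We therefore never measure the thresholds. We write down a \emph{flow} along the positions of the boundary, with sources given by Bob's threshold and sinks given by Alice's. Its squared norm is at most the information cost plus a constant. Some amplitude has to flow backwards, but it decays geometrically with the distance, and we carry it in a second, damped flow. The flows of all messages together solve a single skew-Hermitian equation $Lh=\psi_0-\psi_r$ with $\|h\|^2=O(I+r)$. Finally we replace $L$ by an operator that the players can access with $O(1)$ qubits, and convert $\psi_0$ into $\psi_r$ with $O(\|h\|^2/\delta^2)$ accesses.

Several ingredients are adapted from elsewhere. The decay of the backward flow is a form of the operator inequality of Lin, Kim and Hsieh~\cite{LKH23}. The code combines embezzlement~\cite{vDH03} with a fourth-moment estimate, as in proofs of the operator space Grothendieck inequality~\cite{HM08,RV14}. Checking an entangled state by permuting copies of it is an idea of Harrow and Leung~\cite{HL11}; see also~\cite{AHL14}. The last step uses the walk of Low and Chuang~\cite{LC19} as a transducer in the sense of Belovs, Jeffery and Yolcu~\cite{BY23,BJY24}. We prove everything that we need from these sources.

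\subsection*{Organization of the paper}

Section~\ref{sec:prelims} fixes the models. Section~\ref{sec:two} derives Theorems~\ref{thm:net} and~\ref{thm:server} from Theorem~\ref{thm:comp}, which is proved in Sections~\ref{sec:diagram} and~\ref{sec:run}. Section~\ref{sec:k} treats $k$ terminals, and Section~\ref{sec:apps} proves the direct sum theorems.

\section{Preliminaries}\label{sec:prelims}

Registers are finite dimensional and logarithms are binary. We write $\id$ for an identity operator, $\im$ for the imaginary unit and $H$ for von Neumann entropy. A \emph{contraction} is an operator of norm at most one. In a relation $P$, the players receive inputs $x,y$ from finite sets, and each produces an output. They succeed if the inputs and outputs together lie in $P$. For a Boolean function, any constant error below $1/2$ can be reduced to $1/3$ by $O(1)$ repetitions.

\subsection{Protocols and information cost}

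Protocols have a fixed order of speaking and fixed message sizes. By deferring measurements and placing all ancillas in the initial shared state, we may assume that all operations before the final measurements are unitary. The input is a pure state of Alice's input register, Bob's input register and a reference register $R$ that nobody touches. An input distribution $\mu$ is represented by
\[
\psi_\mu=\sum_{x,y}\sqrt{\mu(x,y)}\,\ket x\ket y\ket{x,y}_R .
\]

Let $\psi_t\in\cA_t\otimes\cB_t\otimes R$ be the state after $t$ messages, where Alice holds $\cA_t$ and Bob holds $\cB_t$. Suppose Bob sends message $t$. Put $A=\cA_{t-1}$ and $B=\cB_t$. Bob applies a unitary $\cB_{t-1}\to M\otimes B$ and sends $M$, and Alice applies a unitary $A\otimes M\to\cA_t$. Using these unitaries as identifications, we regard $\psi_{t-1}$ and $\psi_t$ as the same state of $AMBR$. The information cost of the message is
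\begin{equation}\label{eq:It}
I_t=I(M;R\,|\,A)=H(AM)-H(A)+H(MB)-H(B)=I(M;R\,|\,B),
\end{equation}
where the equalities use purity. Messages from Alice are treated symmetrically. We always have $0\le I_t\le2\log\dim M$. The \emph{information cost} of the protocol is $\sum_tI_t$, which is twice the quantity defined in~\cite{Tou15}.

\subsection{The Server model}

Carol holds $x$, David holds $y$, and the server holds no input. The three share an arbitrary state that is independent of the inputs. In each round, Carol and David apply local unitaries and send registers to the server. The server then applies a unitary and sends registers to each of them. Carol and David produce the outputs. The cost is the total number of qubits sent by Carol and David. Direct messages between them can be forwarded by the server at no extra cost.

A round in which Carol and David send nothing can be removed. Their unitaries are postponed, and the server's action is moved to the previous round or absorbed into the shared state. So a protocol of cost $c$ may be assumed to have at most $c$ rounds.

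\subsection{The timed graph}

The timed graph $G^{(\tau)}$ has vertices $V\times\{0,\dots,\tau\}$. For $0\le t<\tau$ it has an arc of capacity one from $(u,t)$ to $(v,t+1)$ for each edge $uv$ in each direction, and an arc of infinite capacity from $(v,t)$ to $(v,t+1)$. For fixed $a,b$, let $\Phi(\tau)$ be the maximum flow from $(a,0)$ to $(b,\tau)$. Then $\tr(G,\{a,b\},n')$ is the least $\tau$ with $\Phi(\tau)\ge n'$. Repeating a flow shows that $\Phi(j\tau)\ge j\Phi(\tau)$ for every positive integer $j$.

\begin{lemma}[{\cite[Lemma 12]{CLLR17}}]\label{lem:levels}
There is a map $\ell:V\to\{0,\dots,\tau+1\}$ with $\ell_a=0$, $\ell_b=\tau+1$ and $\sum_{uv\in E}\max\{|\ell_u-\ell_v|-1,0\}\le\Phi(\tau)$.
\end{lemma}

\begin{proof}
Take a minimum cut in $G^{(\tau)}$. Let $\ell_v$ be the first $t$ for which $(v,t)$ is on the source side, or $\tau+1$ if there is none. All later copies of $v$ are on the source side too. An edge $uv$ with $\ell_u\le\ell_v$ thus contributes one cut arc for each $t$ with $\ell_u\le t\le\ell_v-2$.
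\end{proof}

\section{The case of $k=2$}\label{sec:two}

In this section we assume Theorem~\ref{thm:comp} and prove Theorems~\ref{thm:net} and~\ref{thm:server}.

\begin{lemma}\label{lem:net-server}
A $\tau$-round protocol on $G$ with terminals $a,b$ can be simulated exactly by a server protocol with $\tau$ rounds and cost at most $2\Phi(2\tau)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:levels} with $2\tau$ in place of $\tau$. After round $t\in\{0,\dots,\tau\}$, Carol holds the nodes with $\ell_v\le t$, David holds those with $\ell_v\ge2\tau+1-t$, and the server holds the rest. These sets are disjoint, Carol always holds $a$, and David always holds $b$.

In round $t$, each party performs the operations of the nodes it held after round $t-1$. Every outgoing qubit, and the memory of every node, is then passed to its new holder through the server. Memories move only away from the server, which is free. Carol pays for a qubit from $u$ to $v$ exactly when $\ell_u<t<\ell_v$. David pays for it exactly when $\ell_v<2\tau+1-t<\ell_u$. Each of them therefore pays at most $\max\{|\ell_u-\ell_v|-1,0\}$ on the edge $uv$ in total.
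\end{proof}

\begin{lemma}\label{lem:server-info}
A server protocol with $s$ rounds and cost $c$ can be simulated exactly by a two-party protocol with at most $2s$ messages whose information cost on every input state is at most $4c$.
\end{lemma}

\begin{proof}
Alice plays Carol, and Bob plays both David and the server. Let Carol send $c_1$ qubits and David $c_2$ qubits, and put $g_t=I(R;\cA_t)$. By~\eqref{eq:It} and the chain rule, a message to Alice raises $g$ by $I_t$, and a message from Alice lowers it by $I_t$. The messages from Alice have total information cost at most $2c_1$. If there are $r$ messages, it follows that
\[
\sum_tI_t\le g_r-g_0+4c_1 .
\]
Now consider the mutual information between $R$ and the registers of Carol and the server together. Initially it equals $g_0$, because the shared state is independent of the input. It can increase only when David sends a qubit, and then by at most $2$. At the end it is at least $g_r$. Hence $g_r-g_0\le2c_2$.
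\end{proof}

\begin{lemma}\label{lem:minimax}
Suppose that for every input distribution $\mu$, the relation $P$ has a protocol with at most $r$ messages, average error at most $\eps$ under $\mu$, and information cost at most $I$ on $\psi_\mu$. Then $Q^*_{\eps+\delta}(P)=O((I+r)/\delta^2)$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:comp} with $\delta/2$ and then make the original final measurements. Measuring $R$ shows that the resulting protocol has average error at most $\eps+\delta/2$ under $\mu$. Its cost is at most a number $q=O((I+r)/\delta^2)$ that does not depend on $\mu$. Pad each such protocol so that the players alternately send $2q$ single qubits. Protocols of this form can be mixed using shared randomness, so their vectors of error probabilities form a convex set. By the minimax theorem, the infimum of their worst-case errors is at most $\eps+\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:server}]
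An optimal server protocol has cost $c=\Qsv_\eps(P)$ and at most $c$ rounds. If $c=0$, the players need no communication. Otherwise apply Lemmas~\ref{lem:server-info} and~\ref{lem:minimax} with $r=2c$ and $I=4c$. For a function, take $\eps=1/3$ and $\delta=1/12$, and reduce the error by repetition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:net}]
Let $\tau=Q_\eps(P,G,\{a,b\})$. Lemma~\ref{lem:net-server} and Theorem~\ref{thm:server} give an integer $j=O(1/\delta^2)$ such that
\[
Q^*_{\eps+\delta}(P)\le j\,\Phi(2\tau)\le\Phi(2j\tau).
\]
This is the second statement. The first follows in the same way from $Q^*(f)=O(\Qsv(f))$.
\end{proof}

\section{From protocols to linear equations}\label{sec:diagram}

We begin by describing the equations that we will use. Fix a finite index set $J$.

\begin{defn}\label{def:diagram}
A \emph{diagram} has finitely many nodes, and each node $v$ has finite dimensional spaces $\cA_v,\cB_v$. A node is either \emph{plain}, with $\cH_v=\cA_v\otimes\cB_v\otimes R$, or a \emph{wire}, with $\cH_v=\cA_v\otimes\cB_v\otimes R\otimes\ell_2(J\times\Z)$. On a wire, the shift is $(SF)_{j,\theta}=F_{j,\theta-1}$.

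Each node meets at most $8$ \emph{links}. A link from $u$ to $v\ne u$ is an operator $\Lambda:\cH_u\to\cH_v$ of one of three kinds.
\begin{enumerate}
\item \emph{Bob's link.} Here $u$ is plain, $v$ is a wire and $\cA_u=\cA_v$. We have $(\Lambda x)_{j,\theta}=\beta_{j,\theta}x$ for operators $\beta_{j,\theta}:\cB_u\to\cB_v$, finitely many of them nonzero, such that
\[
\sum_{j,\theta}\beta_{j,\theta}^\dagger\beta_{j,\theta}\preceq4\cdot\id,\qquad
\sum_{j,\theta}4^{\theta}\beta_{j,\theta}\beta_{j,\theta}^\dagger\preceq4\cdot\id .
\]
\item \emph{Alice's link.} This is the same with the players exchanged and $4^{-\theta}$ in place of $4^\theta$.
\item \emph{Wire link.} Here $u$ and $v$ are wires with the same spaces, and $\Lambda$ is $c\id$, $cS$ or $cS^{-1}$ with $|c|\le1$.
\end{enumerate}
The operator of the diagram is $L=\sum_\Lambda(\Lambda-\Lambda^\dagger)$, acting on $\bigoplus_v\cH_v$. Let $\phi,\phi'$ be unit vectors at two distinct plain nodes $\nin,\nout$. A \emph{witness} for $(\phi,\phi')$ is a vector $h$ with
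\[
h_\nin=\phi,\qquad h_\nout=\phi',\qquad Lh=\phi-\phi'.
\]
\end{defn}

Thus a link from $u$ to $v$ contributes $\Lambda h_u$ to $(Lh)_v$ and $-\Lambda^\dagger h_v$ to $(Lh)_u$. Links of the first two kinds have norm at most $2$. The definition is unchanged if we exchange the players and replace $\theta$ by $-\theta$.

Theorem~\ref{thm:comp} is an immediate consequence of the next two lemmas.

\begin{lemma}\label{lem:witness}
If a protocol has $r\ge1$ messages and information cost $I$, then some diagram has a witness $h$ for $(\psi_0,\psi_r)$ with $\|h\|^2\le I+91r+1$.
\end{lemma}

\begin{lemma}\label{lem:run}
If a diagram has a witness $h$ for $(\phi,\phi')$, then an entanglement-assisted protocol with $O(\|h\|^2/\delta^2)$ qubits converts $\phi$ into a state within trace distance $\delta$ of $\phi'$, without touching $R$.
\end{lemma}

The rest of this section proves Lemma~\ref{lem:witness}. The diagram has plain nodes $0,\dots,r$, and $h$ takes the value $\psi_t$ at node $t$. For each message we add four wires and some links, which contribute $\psi_{t-1}-\psi_t$ to $Lh$. The sum of these contributions is $\psi_0-\psi_r$.

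By symmetry, consider a message from Bob. With the identifications of Section~\ref{sec:prelims}, both $\psi_{t-1}$ and $\psi_t$ are one state $\psi$ of $AMBR$. Node $t-1$, which we call $x$, is split as $A\otimes(MB)$. Node $t$, which we call $y$, is split as $(AM)\otimes B$. We index a basis of $M$ by elements of $J$, and set operators with any other index to zero.

\subsection{The two thresholds}

For $X\in\{A,AM,MB,B\}$, let $\rho_X$ be the marginal of $\psi$ and put $\sigma_X=\frac12(\rho_X+\id/\dim X)$. These states have full rank and satisfy $\Tr_M\sigma_{AM}=\sigma_A$ and $\Tr_M\sigma_{MB}=\sigma_B$. For $m\in\Z$, let $P^X_m$ project onto the eigenvalues of $\sigma_X$ in $(4^{-m-1},4^{-m}]$. Put $N_X=\sum_mmP^X_m$, so that
\[
\sigma_X\preceq4^{-N_X}\preceq4\sigma_X .
\]
Since $\sigma_X$ commutes with $\rho_X$ and is at least $\rho_X/2$, we have $H(X)\le-\Tr\rho_X\log\sigma_X\le H(X)+1$. Hence $H(X)-2\le2\langle\psi,N_X\psi\rangle\le H(X)+1$, and~\eqref{eq:It} gives
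\begin{equation}\label{eq:energy}
\big\langle\psi,(N_{AM}-N_A+N_{MB}-N_B)\psi\big\rangle\le I_t/2+3 .
\end{equation}

For $\theta\in\Z$, define operators on $AM$ and on $MB$ by
\[
a_\theta=\sum_mP^A_mP^{AM}_{m+\theta},\qquad b_\theta=\sum_mP^B_mP^{MB}_{m-\theta}.
\]
Only finitely many are nonzero. From the definitions,
\begin{equation}\label{eq:moments}
\sum_\theta a_\theta=\sum_\theta b_\theta=\id,\qquad
\sum_\theta\theta a_\theta=N_{AM}-N_A,\qquad
\sum_\theta\theta b_\theta=N_B-N_{MB}.
\end{equation}

\begin{claim}\label{clm:ab}
The sums $\sum_\theta a_\theta^\dagger a_{\theta+i}$ and $\sum_\theta b_\theta^\dagger b_{\theta+i}$ equal $\id$ for $i=0$ and vanish for $i\neq0$. Moreover,
\[
\sum_\theta4^{-\theta}\Tr_M(a_\theta a_\theta^\dagger)\preceq4\cdot\id,\qquad
\sum_\theta4^{\theta}\Tr_M(b_\theta b_\theta^\dagger)\preceq4\cdot\id .
\]
\end{claim}

\begin{proof}
We treat $b$, since $a$ is symmetric. Substituting $m'=m-\theta$ gives
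\[
\sum_\theta b_\theta^\dagger b_{\theta+i}=\sum_{m,m'}P^{MB}_{m'}P^B_mP^{MB}_{m'-i}=\sum_{m'}P^{MB}_{m'}P^{MB}_{m'-i},
\]
which proves the first statement. Next, $b_\theta b_\theta^\dagger=\sum_mP^B_mP^{MB}_{m-\theta}P^B_m$. Therefore
\[
\sum_\theta4^\theta\Tr_M(b_\theta b_\theta^\dagger)=\sum_m4^mP^B_m\Tr_M\big(4^{-N_{MB}}\big)P^B_m
\preceq4\sum_m4^mP^B_m\sigma_BP^B_m\preceq4\cdot\id .\qedhere
\]
\end{proof}

Put $\alpha_{j,\theta}=\bra j_Ma_\theta$, which maps $AM$ to $A$, and $\beta_{j,\theta}=\bra j_Mb_\theta$, which maps $MB$ to $B$. We use four families of operators as links:
\[
\begin{array}{c|c|c|c|c}
\text{link}&\text{entry }(j,\theta)&\text{owner}&\text{source}&\text{spaces of the target wire}\\\hline
J_B&\beta_{j,\theta}&\text{Bob}&x&A,\ B\\
J_A&\alpha_{j,\theta}&\text{Alice}&y&A,\ B\\
\widetilde J_A&2^{\theta}\alpha_{j,-\theta}^\dagger&\text{Alice}&x&AM,\ MB\\
\widetilde J_B&2^{-\theta}\beta_{j,-\theta}^\dagger&\text{Bob}&y&AM,\ MB
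\end{array}
\]
All four satisfy Definition~\ref{def:diagram}, by Claim~\ref{clm:ab}. For $J_A$ and $J_B$, the first sum in the definition is $\id$ and the second is at most $4\cdot\id$. For $\widetilde J_A$ and $\widetilde J_B$ the two sums are interchanged. Put $T=\frac12S^{-1}$. Then $T^\dagger\widetilde J_B$ is also a valid link of Bob's, since its first sum is a quarter of that of $\widetilde J_B$ and its second sum is the same.

The first part of Claim~\ref{clm:ab} says that
\begin{equation}\label{eq:wander}
J_A^\dagger J_A=J_B^\dagger J_B=\id,\qquad J_A^\dagger S^iJ_A=J_B^\dagger S^iJ_B=0\quad(i\ne0).
\end{equation}
Define
\[
U_i=J_A^\dagger S^iJ_B=\sum_\theta a_{\theta+i}^\dagger b_\theta=\sum_{j,\theta}\alpha_{j,\theta+i}^\dagger\otimes\beta_{j,\theta}.
\]
This is the part of the message for which Alice's threshold exceeds Bob's by $i$. The other two links give a second factorization of the same operators:
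\begin{equation}\label{eq:back}
\widetilde J_B^\dagger T^i\widetilde J_A=2^{-i}\sum_{j,\theta}2^{\theta+i}2^{-\theta}\,\alpha_{j,-\theta-i}^\dagger\otimes\beta_{j,-\theta}=U_{-i}\qquad(i\ge0).
\end{equation}
In particular, $\|U_{-i}\|\le4\cdot2^{-i}$ for $i\ge0$.

\subsection{The flow}

Let $d=J_B\psi-J_A\psi$, and write $d_\theta$ for its component at position $\theta$. It has finite support, and $\sum_\theta d_\theta=0$ by~\eqref{eq:moments}. So the flow
\[
F_\theta=\sum_{\theta'\le\theta}d_{\theta'}=-\sum_{\theta'>\theta}d_{\theta'}
\]
has finite support and satisfies $(\id-S)F=d$.

\begin{claim}\label{clm:flow}
$\|F\|^2\le I_t/2+19$.
\end{claim}

\begin{proof}
Take the inner product of the two expressions for $F_\theta$ and sum over $\theta$. Using~\eqref{eq:wander},
\[
\|F\|^2=-\sum_{i\ge1}i\,\langle S^id,d\rangle=\sum_{i\in\Z}|i|\,\Re\langle\psi,U_i\psi\rangle .
\]
By~\eqref{eq:moments}, $\sum_iiU_i=N_{AM}-N_A+N_{MB}-N_B$. Hence~\eqref{eq:energy} and~\eqref{eq:back} give
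\[
\|F\|^2\le I_t/2+3+2\sum_{i\ge1}i\,\|U_{-i}\|\le I_t/2+3+8\sum_{i\ge1}i2^{-i}=I_t/2+19 .\qedhere
\]
\end{proof}

\subsection{The equation}

\begin{proof}[Proof of Lemma~\ref{lem:witness}]
We add four wires, named after the values that $h$ takes on them. Two have spaces $A,B$ and carry $F$ and $F'=SF$. The other two have spaces $AM,MB$ and carry
\[
Z=(\id-T)^{-1}\widetilde J_A\psi,\qquad Z'=(\id-T^\dagger)^{-1}(\id+T^\dagger)\widetilde J_B\psi .
\]
The links are as follows, where two operators separated by a comma are parallel links:
\[
\begin{array}{lll}
x\to F:\ -J_B\qquad&y\to F:\ J_A\qquad&F\to F':\ \id,\ -S\\[2pt]
x\to F':\ -J_B&y\to F':\ J_A&\\[2pt]
x\to Z':\ -\widetilde J_A&y\to Z:\ \widetilde J_B,\ T^\dagger\widetilde J_B\qquad&Z\to Z':\ \id,\ -T .
\end{array}
\]
Every node meets at most four of these links, so the complete diagram has degree at most $8$. On the four wires,
\begin{align*}
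(Lh)_{F'}&=(\id-S)F-d=0, & (Lh)_{Z'}&=(\id-T)Z-\widetilde J_A\psi=0,\\
(Lh)_{F}&=(S^{-1}-\id)F'-d=0, & (Lh)_{Z}&=-(\id-T^\dagger)Z'+(\id+T^\dagger)\widetilde J_B\psi=0 .
\end{align*}

To evaluate the contributions at $x$ and $y$, put $c_0=1$ and $c_i=2$ for $i\ge1$, and let $Y=\sum_{i\ge0}c_iU_{-i}$. The two expressions for $F_\theta$ give, at each position,
\[
F+F'=\sum_{i\ge0}c_iS^id=-\sum_{i\ge0}c_iS^{-i}d .
\]
Apply $J_B^\dagger$ to the first sum and $J_A^\dagger$ to the second. By~\eqref{eq:wander},
\[
J_B^\dagger(F+F')=\psi-Y^\dagger\psi,\qquad J_A^\dagger(F+F')=\psi-Y\psi .
\]
On the other hand, $(\id+T)(\id-T)^{-1}=\sum_{i\ge0}c_iT^i$. So~\eqref{eq:back} gives
\[
\widetilde J_A^\dagger Z'=Y^\dagger\psi,\qquad\widetilde J_B^\dagger(\id+T)Z=Y\psi .
\]
The contributions of this message at $x$ and at $y$ are therefore
\[
J_B^\dagger(F+F')+\widetilde J_A^\dagger Z'=\psi
\qquad\text{and}\qquad
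-J_A^\dagger(F+F')-\widetilde J_B^\dagger(\id+T)Z=-\psi,
\]
as required.

Finally, $\|Z\|\le4$ and $\|Z'\|\le6$. By Claim~\ref{clm:flow}, the four wires contribute at most $I_t+90$ to $\|h\|^2$. The plain nodes contribute $r+1$ in total.
\end{proof}

\section{From linear equations to protocols}\label{sec:run}

We now prove Lemma~\ref{lem:run}. The index of a wire belongs to neither player, so we first replace wires by registers that the players hold.

A \emph{local diagram} has only plain nodes, each meeting at most $16$ links. A link from $u$ to $v\ne u$ is an operator $\alpha\otimes\beta$, where $\alpha:\cA_u\to\cA_v$ and $\beta:\cB_u\to\cB_v$ are contractions. Its operator $\widehat L$ is defined as before. An \emph{$\eta$-witness} for $(\phi,\phi')$ is a vector $\hat h$ with $\hat h_\nin=\phi$, $\hat h_\nout=\phi'$ and $\|\widehat L\hat h-(\phi-\phi')\|\le\eta$.

\begin{lemma}\label{lem:local}
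Suppose a diagram has a witness $h$ for $(\phi,\phi')$. For every $\eta>0$ there are a bipartite pure state $\Gamma$ and a local diagram with an $\eta$-witness for $(\phi\otimes\Gamma,\phi'\otimes\Gamma)$ of norm $O(\|h\|)$. The implied constant does not depend on $\eta$.
\end{lemma}

\begin{lemma}\label{lem:walk}
For every $W\ge1$ and $\delta$ there is an $\eta>0$ with the following property. If a local diagram has an $\eta$-witness for $(\phi,\phi')$ of squared norm at most $W$, then $O(W/\delta^2)$ qubits of communication suffice to convert $\phi$ into $\phi'$ up to trace distance $\delta$, without touching $R$.
\end{lemma}

Lemma~\ref{lem:run} follows: take $W=O(\|h\|^2)$ from Lemma~\ref{lem:local}, take $\eta$ from Lemma~\ref{lem:walk}, and let the players share $\Gamma$ in advance.

\subsection{Removing the wires}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Choose $D$ so large that the links of Alice and Bob vanish at positions $|\theta|>D$, and that erasing these positions from $h$ changes $Lh$ by at most $\eta/2$. This is possible because $L$ is bounded. From now on $h$ is the truncated vector. Let $\nu>D+1$ be an integer. We write $o(1)$ for terms that tend to zero as $\nu\to\infty$ with everything chosen so far fixed.

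\medskip\noindent\emph{Step 1: the code.}
Let $\mathcal I$ be the set of pairs $(j,s)$ with $j\in J$ and $s\in\{0,1\}^{2m}$ for some $\nu<m\le2\nu$. For such an $s$, let $\pre$ be its first $m+\theta$ bits and $\suf$ its last $m-\theta$ bits.

A \emph{cell} consists of two registers for each player. The first has a basis indexed by the binary strings of length at most $3\nu$. The second has a basis indexed by $\xi\in\{1,\im,-1,-\im\}^{\mathcal I}$. We identify a vector-valued function $g(\xi)$ with the vector $4^{-|\mathcal I|/2}\sum_\xi g(\xi)\otimes\ket\xi\ket\xi$. Its squared norm is the mean of $\|g(\xi)\|^2$ over uniform $\xi$, and either player can apply operators that depend on $\xi$. For $|\theta|\le D+1$ define
\[
\Omega_\theta=\frac1{\sqrt\nu}\sum_{m=\nu+1}^{2\nu}2^{-(m+\theta)/2}\sum_{s\in\{0,1\}^{m+\theta}}\ket s\ket s,
\qquad
\omega_{j,\theta}=\frac1{\sqrt\nu}\sum_{m=\nu+1}^{2\nu}2^{-m}\sum_{s\in\{0,1\}^{2m}}\xi_{j,s}\ket{\pre}\ket{\suf}.
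\]
Put $\Omega=\Omega_0$. The $\Omega_\theta$ are unit vectors with $\Omega_\theta=\Omega+o(1)$, and the $\omega_{j,\theta}$ are orthonormal.

Each node $v$ of the given diagram becomes a node of the local diagram, with spaces $\cA_v,\cB_v$ and one cell. Encode vectors isometrically by
\[
\iota x=x\otimes\Omega\quad\text{on plain nodes},\qquad
\iota F=\sum_{j,\theta}F_{j,\theta}\otimes\omega_{j,\theta}\quad\text{on wires},
\]
and set $\hat h_v=\iota h_v$.

Let $\widehat S$ move the first bit of Bob's string to the end of Alice's string, giving zero where this is impossible. It is a sum of two products of local contractions, one for each value of the bit. For $|\theta|\le D$ we have $\widehat S\omega_{j,\theta}=\omega_{j,\theta+1}$ and $\widehat S^\dagger\omega_{j,\theta}=\omega_{j,\theta-1}$. So each wire link is reproduced exactly on $\hat h$ by at most two local links.

\medskip\noindent\emph{Step 2: the links of Alice and Bob.}
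Let $\Lambda=(\beta_{j,\theta})$ be a link of Bob's from $u$ to $v$. Define an operator on Bob's registers by
\[
X=\sum_{(j,s)\in\mathcal I}\xi_{j,s}X_{j,s},\qquad
X_{j,s}=\sum_{|\theta|\le D}2^{-(m-\theta)/2}\,\beta_{j,\theta}\otimes\ket{\suf}\bra{\pre}\qquad(|s|=2m).
\]

\begin{claim}\label{clm:code}
For fixed $x\in\cH_u$ and fixed $F\in\cH_v$ supported on $|\theta|\le D$,
\[
X\iota x=\iota\Lambda x+o(1),\qquad X^\dagger\iota F=\iota\Lambda^\dagger F+z+o(1),
\]
where $\|z\|\le2\|F\|$ and $(\id\otimes\bra\Omega)z=0$.
\end{claim}

\begin{proof}
Expanding $X(x\otimes\Omega)$ gives $\sum_{j,\theta}\beta_{j,\theta}x\otimes\omega_{j,\theta}$, except that the terms of $\omega_{j,\theta}$ with $m+\theta\notin(\nu,2\nu]$ are missing. The squared error is at most $(D/\nu)\|\Lambda x\|^2$.

For the second identity, write $\iota F=\sum_{p\in\mathcal I}\xi_pf_p$, where
\[
f_{j,s}=\nu^{-1/2}2^{-m}\sum_\theta F_{j,\theta}\otimes\ket{\pre}\ket{\suf}.
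\]
Then $\sum_p\|f_p\|^2=\|F\|^2$ and
\[
X^\dagger\iota F=\sum_pX_p^\dagger f_p+z,\qquad z=\sum_{p\ne p'}\overline{\xi_p}\,\xi_{p'}X_p^\dagger f_{p'} .
\]
Strings of different lengths are orthogonal, and each prefix of length $m+\theta$ has $2^{m-\theta}$ extensions. Hence
\[
\sum_pX_p^\dagger f_p=\sum_{j,\theta}\beta_{j,\theta}^\dagger F_{j,\theta}\otimes\Omega_\theta=\iota\Lambda^\dagger F+o(1).
\]
Similarly, each suffix of length $m-\theta$ occurs $2^{m+\theta}$ times. Writing $E_l$ for the projector onto strings of length $l$, we get
\[
\sum_pX_pX_p^\dagger=\sum_{j,\theta}4^\theta\beta_{j,\theta}\beta_{j,\theta}^\dagger\otimes\sum_{m=\nu+1}^{2\nu}E_{m-\theta}\preceq4\cdot\id .
\]
The functions $\overline{\xi_p}\,\xi_{p'}$ with $p\neq p'$ are orthonormal and have mean zero. Since $\Omega$ does not depend on $\xi$, the vector $z$ has no component along $\Omega$. Also $\|z\|^2=\sum_{p\ne p'}\|X_p^\dagger f_{p'}\|^2\le4\|F\|^2$.
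\end{proof}

For a link of Alice's, use $X_{j,s}=\sum_\theta2^{-(m+\theta)/2}\alpha_{j,\theta}\otimes\ket{\pre}\bra{\suf}$ on her registers. The same proof applies, with $4^{-\theta}$ and $\Omega_{-\theta}$.

The norm of $X$ may be large, so $X$ cannot itself be a link. Put $N=(\id+X^\dagger X)^{-1/2}$. Both $N$ and $XN$ are contractions acting on one player's registers. Add two nodes $u',u''$ with the same spaces as $u$, and the links
\[
u'\to v:\ XN,\qquad u'\to u'':\ -N,\qquad u\to u'':\ \id .
\]
Set $\hat h_{u'}=N^{-1}\iota h_u$ and $\hat h_{u''}=X^\dagger\iota h_v$. The three links contribute $X\iota h_u$ at $v$, $-X^\dagger\iota h_v$ at $u$, and zero at $u'$ and $u''$. By Claim~\ref{clm:code},
\[
\|\hat h_{u'}\|^2=\|h_u\|^2+\|X\iota h_u\|^2\le5\|h_u\|^2+o(1),\qquad\|\hat h_{u''}\|\le4\|h_v\|+o(1).
\]
After doing this for every link of Alice and Bob, we have
\[
\widehat L\hat h=\iota(Lh)+\sum_uz_u+o(1).
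\]
Here $z_u$ lies at the originally plain node $u$ and has no component along $\Omega$. Since degrees are bounded, $\sum_u\|z_u\|^2$ and $\|\hat h\|^2$ are both $O(\|h\|^2)$ for large $\nu$.

\medskip\noindent\emph{Step 3: cancelling the vectors $z_u$.}
Take a complete binary tree of depth $l$. At every node of the local diagram, regard the existing cell as the root of this tree, and add a cell in the state $\Omega$ for each other vertex. The existing links act trivially on the new cells. Let $\Gamma$ be the state with $\Omega$ in every cell.

Properly color the edges of the tree with three colors. Let $\pi_c$ swap the two cells on every edge of color $c$. This operator is a product of local unitaries, is its own inverse, and fixes $\Gamma$. For every originally plain node $u$ and color $c$, add a node $(u,c)$ with the same spaces as $u$, and the two links $\id$ and $-\pi_c$ from $(u,c)$ to $u$. Their contribution at $(u,c)$ is $-(\id-\pi_c)(h_u\otimes\Gamma)=0$.

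For a tree vertex $p$, let $z^{(p)}$ be $z_u$ with the root cell and cell $p$ exchanged. These vectors are mutually orthogonal, because $z^{(p)}$ has no component along $\Omega$ in cell $p$ and equals $\Omega$ in every other cell. If the edge $pp'$ has color $c$, then $\pi_cz^{(p)}=z^{(p')}$. Set
\[
\hat h_{(u,c)}=-\sum_{\substack{pp'\text{ of color }c\\p\text{ the parent of }p'}}2^{-\mathrm{depth}(p')}z^{(p)} .
\]
Then $\sum_c\|\hat h_{(u,c)}\|^2=\sum_{i=1}^l2^{i}4^{-i}\|z_u\|^2\le\|z_u\|^2$. The contribution at $u$ telescopes:
\[
\sum_c(\id-\pi_c)\hat h_{(u,c)}=-z_u+2^{-l}\sum_{p\text{ a leaf}}z^{(p)} .
\]
The last term has norm $2^{-l/2}\|z_u\|$. For large $\nu$ and $l$, the vector $\hat h$ is therefore an $\eta$-witness of norm $O(\|h\|)$. An originally plain node meets at most $8+6$ links, a former wire at most $16$, and every added node two.
\end{proof}

\subsection{The walk}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
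Give Alice the space $\bigoplus_v\cA_v$ and Bob the space $\bigoplus_v\cB_v$. We regard $\bigoplus_v\cH_v$ as the part of the joint space in which both players are at the same node.

\medskip\noindent\emph{One step.}
Greedily split the links into $32$ matchings, some possibly empty. For one matching, let $\alpha$ be the sum of Alice's factors and $\beta$ the sum of Bob's. Both are contractions. On $\bigoplus_v\cH_v$, the sum of the links of the matching is $\alpha\otimes\beta$, and the sum of their adjoints is $\alpha^\dagger\otimes\beta^\dagger$. With $\Re\alpha=(\alpha+\alpha^\dagger)/2$ and $\Im\alpha=(\alpha-\alpha^\dagger)/(2\im)$, we have
\[
-\im(\alpha\otimes\beta-\alpha^\dagger\otimes\beta^\dagger)=2(\Re\alpha\otimes\Im\beta+\Im\alpha\otimes\Re\beta).
\]
Put $\kappa=128$. It follows that $-\im\widehat L/\kappa$ is the restriction of $\frac1{64}\sum_{p=1}^{64}\alpha_p\otimes\beta_p$ for some Hermitian contractions $\alpha_p,\beta_p$.

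Using one extra qubit, extend $\alpha_p$ to the Hermitian unitary
\[
\tilde\alpha_p=\begin{pmatrix}\alpha_p&\sqrt{\id-\alpha_p^2}\\\sqrt{\id-\alpha_p^2}&-\alpha_p\end{pmatrix},
\]
and extend $\beta_p$ likewise with another qubit. These two qubits and six qubits for $p$ form a \emph{control register}. Let $\mathsf V$ be $\sum_p\ket p\bra p\otimes\tilde\alpha_p\otimes\tilde\beta_p$, conjugated by Hadamard gates on the six qubits. Then $\mathsf V$ is a Hermitian unitary, and for $g=\ket0\hat h$,
\[
\mathsf Vg=-\frac\im\kappa\ket0\widehat L\hat h+g^\perp,
\]
where the control register of $g^\perp$ is orthogonal to $\ket0$. Let $\mathsf U=-\im(2\ket0\bra0-\id)\mathsf V$. The players can apply $\mathsf U$ by passing the control register from Alice to Bob and back.

Since $\mathsf V(g+\im\mathsf Vg)=\mathsf Vg+\im g$, the unitary $\mathsf U$ maps
\[
g+\im\mathsf Vg=\ket0\big(\hat h+\widehat L\hat h/\kappa\big)+\im g^\perp
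\qquad\text{to}\qquad
\ket0\big(\hat h-\widehat L\hat h/\kappa\big)+\im g^\perp .
\]
Define $w^\pm=\ket0\big(\hat h\pm(\phi-\phi')/\kappa\big)+\im g^\perp$. Then
\[
\|\mathsf Uw^+-w^-\|\le2\eta/\kappa\le\eta,\qquad\|w^+\|^2=O(W).
\]
The vectors $w^+$ and $w^-$ differ only in the two \emph{ports} $\ket0\otimes\cH_\nin$ and $\ket0\otimes\cH_\nout$. There $w^\pm$ equals $(1\pm1/\kappa)\phi$ and $(1\mp1/\kappa)\phi'$, respectively.

\medskip\noindent\emph{The protocol.}
Add to each player's space a second copy of the summands for $\nin$ and $\nout$, called the \emph{reservoirs}. Extend $\tilde\alpha_p$ and $\tilde\beta_p$ by the identity on them, and let Alice omit the phase $-\im$ there. Let $\phi_\circ,\phi'_\circ$ be the states $\phi,\phi'$ placed in their reservoirs with control register $\ket0$. Then $\mathsf U$ fixes both.

For an integer $n$ to be chosen, put $\lambda=\sqrt{\kappa/(4n)}$ and
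\[
\Psi_t=\sqrt{1-t/n}\;\phi_\circ+\sqrt{t/n}\;\phi'_\circ+\lambda w^+\qquad(0\le t\le n).
\]
In step $t=1,\dots,n$, the players apply $\mathsf U$ and then a real rotation between each port and its reservoir. The two rotations are chosen to map the pairs of coefficients
\begin{align*}
\big((1-1/\kappa)\lambda,\ \sqrt{1-(t-1)/n}\,\big)&\longmapsto\big((1+1/\kappa)\lambda,\ \sqrt{1-t/n}\,\big)&&\text{at }\nin,\\
\big((1+1/\kappa)\lambda,\ \sqrt{(t-1)/n}\,\big)&\longmapsto\big((1-1/\kappa)\lambda,\ \sqrt{t/n}\,\big)&&\text{at }\nout.
\end{align*}
They exist because $4\lambda^2/\kappa=1/n$.

Each rotation costs $O(1)$ qubits. Bob's port and reservoir summands together have the form $\mathbb C^2\otimes\cB_\nin$, or $\mathbb C^2\otimes\cB_\nout$. He coherently moves the label ``port'', ``reservoir'' or ``neither'' into a qutrit and sends it. Conditioned on the control register being $\ket0$, Alice rotates the span of the label pairs (port, port) and (reservoir, reservoir). She returns the qutrit, and Bob reverses his operation.

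Step $t$ is thus a unitary of cost $O(1)$ that maps $\Psi_{t-1}$ to within $\lambda\eta$ of $\Psi_t$. The players do not prepare $w^+$. They start from $\phi_\circ=\Psi_0-\lambda w^+$, so they end within Euclidean distance
\[
2\lambda\|w^+\|+n\lambda\eta
\]
of $\phi'_\circ=\Psi_n-\lambda w^+$. A choice of $n=O(W/\delta^2)$ makes the first term at most $\delta/2$. Taking $\eta=\delta/(2n\lambda)$ does the same for the second. Each player finally outputs the contents of the reservoir for $\nout$, or an arbitrary state if found elsewhere. The trace distance between unit vectors is at most their Euclidean distance, and it does not increase under these last operations.
\end{proof}

This completes the proof of Theorem~\ref{thm:comp}, and with it the proofs of Theorems~\ref{thm:net} and~\ref{thm:server}.

\section{Steiner tree packing and multicommodity flow bounds}\label{sec:k}

Now let $f:(\{0,1\}^n)^K\to\{0,1\}$. In this section $\tO$ and $\tT$ hide factors polylogarithmic in $n$ and the size of $G$.

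Consider the trees in $G$ that contain $K$ and in which any two terminals are at distance at most $\Delta$. Let $\ST(G,K,\Delta)$ be the largest total weight of a fractional packing of such trees that puts weight at most one on each edge. Let $\tm(G,K,n')$ be the least number of rounds in which $n'/k$ units of flow can be sent simultaneously between all ordered pairs of terminals.

For disjoint nonempty $A,B\subseteq K$, let $G_{A,B}$ be $G$ with $A$ and $B$ contracted to nodes $v_A$ and $v_B$, keeping parallel edges. An \emph{$(A,B)$-restriction} of $f$ is a two-party function obtained by giving the inputs in $A$ to Alice, giving those in $B$ to Bob, and fixing the rest. For even $k$ and a function $\gamma:\{1,\dots,k/2\}^2\to\mathbb R_{\ge0}$, put
\[
n_\gamma=\min_{y+z>k/2}\frac{\gamma(y,z)}{y+z-k/2}.
\]

The proofs of Theorems 14 and 19 in~\cite{CLLR17} use the protocol only to bound $\tr$. The rest of those proofs establishes the following facts about graphs.

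\begin{prop}[\cite{CLLR17}]\label{prop:graph}
Let $n'>0$.
\begin{enumerate}
\item If $\tr(G,\{a,b\},n')\le\tau$ for all distinct $a,b\in K$, then $\min_\Delta\big(n'/\ST(G,K,\Delta)+\Delta\big)=\tO(\tau)$.
\item Let $k$ be even. If $\tr\big(G_{A,B},\{v_A,v_B\},\gamma(|A|,|B|)\big)\le\tau$ for all disjoint nonempty $A,B\subseteq K$ of size at most $k/2$, then $\tm(G,K,n_\gamma)=\tO(\tau)$.
\end{enumerate}
\end{prop}

\begin{thm}\label{thm:k}
For every $G$, $K$ and $f$, the following hold.
\begin{enumerate}
\item If for all distinct $a,b\in K$ some $(\{a\},\{b\})$-restriction $f'$ has $Q^*(f')\ge n'>0$, then
\[
\min_\Delta\left(\frac{n'}{\ST(G,K,\Delta)}+\Delta\right)=\tO\big(Q(f,G,K)\big).
\]
\item Let $k$ be even. If for all disjoint nonempty $A,B\subseteq K$ of size at most $k/2$ some $(A,B)$-restriction $f'$ has $Q^*(f')\ge\gamma(|A|,|B|)$, then
\[
\tm(G,K,n_\gamma)=\tO\big(Q(f,G,K)\big).
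\]
\end{enumerate}
\end{thm}

\begin{proof}
A protocol for $f$ on $G$ computes each $(A,B)$-restriction on $G_{A,B}$ in the same number of rounds. By Theorem~\ref{thm:net}, the corresponding hypothesis of Proposition~\ref{prop:graph} holds with $\tau=O(Q(f,G,K))$.
\end{proof}

Both bounds are attained. The inner product of $n$-bit strings has $Q^*=\Omega(n)$~\cite{CDNT98}. Together with the classical upper bound of~\cite[Lemma 17]{CLLR17}, the first part shows that $\bigoplus_{i}\bigwedge_{u\in K}x_u[i]$ takes $\tT\big(\min_\Delta(n/\ST(G,K,\Delta)+\Delta)\big)$ quantum rounds on every network.

For the second part, let $k$ be even and let terminal $u$ hold an $n$-bit string $x_{u,v}$ for each other terminal $v$. Consider the parity of the inner products $\langle x_{u,v},x_{v,u}\rangle$ over all unordered pairs. We may take $\gamma(y,z)=\Omega(nyz)$, and then $n_\gamma=\Omega(nk)$ because $yz\ge(y+z-k/2)k/2$. The function has circuits of size $O(nk^2)$ and logarithmic depth, so by~\cite[Lemma 3]{CLLR17} it takes $\tT(\tm(G,K,nk))$ quantum rounds. For these two examples, Lemma~\ref{lem:net-server} and the nonlocal game method of~\cite{EKNP14} would suffice. Theorem~\ref{thm:k} applies however the two-party bound is proved.

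\section{Applications}\label{sec:apps}

We end with direct sum theorems for two parties and for networks. Write $f^m$ for the task of solving $m$ instances of $f$, with error at most $1/3$ on each instance. The embedding in the next proof is due to Touchette~\cite{Tou15}.

\begin{lemma}\label{lem:ds}
Suppose $f^m$ has a protocol with $r$ messages whose information cost on every input state is at most $I$. Then $Q^*(f)=O(I/m+r)$.
\end{lemma}

\begin{proof}
Fix $\mu$ and run the protocol on $\psi_\mu^{\otimes m}$, with reference registers $R_1,\dots,R_m$. For each $i$ we obtain a protocol for one instance as follows. The real input is placed in coordinate $i$. The other copies of $\psi_\mu$ become part of the shared state, with $R_{<i}$ given to Alice and $R_{>i}$ given to Bob. This protocol has error at most $1/3$.

In it, a message to Alice has information cost $I(M;R_i\,|\,AR_{<i})$, and a message to Bob has information cost $I(M;R_i\,|\,BR_{>i})$. By the chain rule, these sum over $i$ to the cost of the same message in the original protocol. So for some $i$ the information cost is at most $I/m$. Apply Lemma~\ref{lem:minimax} with $\delta=1/12$ and reduce the error by repetition.
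\end{proof}

Corollary~\ref{cor:ds} follows, since a protocol with $q$ qubits has information cost at most $2q$. On a network we obtain the following bound.

\begin{thm}
For every $G$, $a,b$, $f$ and $m$,
\[
Q(f^m,G,\{a,b\})=\Omega\Big(\min\big\{Q^*(f),\ \tr\big(G,\{a,b\},m\,Q^*(f)\big)\big\}\Big).
\]
\end{thm}

\begin{proof}
Let $\tau=Q(f^m,G,\{a,b\})$. Lemmas~\ref{lem:net-server} and~\ref{lem:server-info} give a two-party protocol for $f^m$ with at most $2\tau$ messages and information cost at most $8\Phi(2\tau)$. By Lemma~\ref{lem:ds}, $Q^*(f)=O(\Phi(2\tau)/m+\tau)$. So either $Q^*(f)=O(\tau)$, or $m\,Q^*(f)\le j\Phi(2\tau)\le\Phi(2j\tau)$ for an absolute constant $j$.
\end{proof}

\end{document}
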